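# Lagrangian solutions of the 2D Euler equations beyond equi-integrability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bohun, Bouchut and Crippa proved existence of Lagrangian solutions of the planar Euler equations with $L^1$ vorticity, and their stability for equi-integrable data. We extend both results to vorticities that contain, or concentrate to, Dirac masses. We obtain global, stable Lagrangian solutions for an arbitrary $L^1$ vorticity plus countably many point vortices of one sign. Earlier results needed an $L^p$ background with $p>2$ and finitely many separated vortices. We also show that Poupaud's diagonal defect vanishes, so every finite measure with nonnegative singular part is the datum of a global weak solution. Finally, we answer a question of Bohun, Bouchut and Crippa: transport by the flow implies the weak formulation for $L^{4/3}$ vorticity, and for no smaller exponent.

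## 1. Introduction

### 1.1 Definitions

Let $\mathcal M=C_0(\mathbb R^2)^*$ be the space of finite signed measures, with total variation norm $\|\cdot\|$. Put $K(x)=x^\perp/(2\pi|x|^2)$, $K(0)=0$, and
$$H_\phi(x,y)=\tfrac12K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y)).$$
A **weak solution** on $[0,T]$ is a bounded, weak-$*$ continuous curve $\omega_t\in\mathcal M$ such that
$$\int\phi\,d\omega_t-\int\phi\,d\omega_0=\int_0^t\!\!\iint H_\phi\,d\omega_s\,d\omega_s\,ds\qquad(\phi\in C_c^\infty(\mathbb R^2),\ 0\le t\le T).\tag{1}$$
This is the symmetrized vorticity formulation of [3, 10, 21]. The velocity is $v=K*\omega$. "Global" means defined on $[0,\infty)$ and a solution on every $[0,T]$.

A **flow** of $v$ is a Borel map $X$ such that, for a.e. $x$, $X_t(x)=x+\int_0^tv_s(X_s(x))\,ds$ for all $t$, and such that each $X_t$ preserves Lebesgue measure and is invertible up to null sets. We write $X_{s,t}=X_s\circ X_t^{-1}$.

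A **Lagrangian weak solution** is a weak solution of the form
$$\omega_t=f_t+\sum_{i\in I}\gamma_i\delta_{z_i(t)},\qquad f_t=f_0\circ X_t^{-1}.\tag{2}$$
Here $f_0\in L^1$, $I$ is at most countable, $\gamma\in\ell^1(I)$, $\gamma_i\ne0$, the $z_i$ are continuous, and $X$ is a flow of the full velocity $K*\omega$.

For $I=\emptyset$ these are the Lagrangian symmetrized solutions of [3]. Suppose instead that $f_0\in L^1\cap L^p$ with $p>2$, $I$ is finite, and the $z_i(t)$ are distinct. Subtracting the transport equation for $f$ from (1) then gives the usual vortex-wave law
$$\dot z_i=(K*f)(z_i)+\sum_{j\ne i}\gamma_jK(z_i-z_j).$$
For $p\le2$ the term $(K*f)(z_i)$ need not be defined, and (1) takes the place of this law.

### 1.2 Previous results

*Integrable vorticity.* Bohun, Bouchut and Crippa [3], using the linear theory of [4], proved existence for $\omega_0\in L^1$. They also proved strong compactness of velocities and flows for equi-integrable data. The Lagrangian property was later obtained for vanishing viscosity limits [9] and for the vortex-blob method [7]. Nguyen [19] extended the linear theory to singular integrals of $BV$ functions. None of these results covers a point vortex. Solutions are not unique, even when the vorticity is in every $L^p$ with $p<\infty$ [6], so stability statements require subsequences.

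*Point vortices in a background.* Existence is due to Marchioro and Pulvirenti [16] for bounded $f_0$. Lopes Filho, Miot and Nussenzveig Lopes [15] treated $f_0\in L^p$, $p>2$, with finitely many vortices, up to collision. The flow was constructed in [8], again for $p>2$ and separated vortices with Lipschitz paths. See [18] for a related linear theory, and [17] for an Eulerian existence result with a vortex-sheet background. Bjorland [2] obtained the one-vortex system as a limit of Euler solutions, for backgrounds with higher integrability.

*Measures.* Delort [10] and Vecchi and Wu [22] proved existence when the singular part has a sign and the energy is locally finite. Li [14] recently removed the sign condition by convex integration, for compactly supported data in $H^{-1}$. These energy conditions exclude atoms. For nonnegative measures with atoms, Poupaud [20] obtained (1) with an additional diagonal defect measure. Concentration was known to be harmless along sufficiently regular curves [20, 21].

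### 1.3 Results

Fix a radial mollifier $0\le\eta\in C_c^\infty(B_1)$, and write $h_\varepsilon=\varepsilon^{-2}h(\cdot/\varepsilon)$ for kernels $h$. Let
$$K^\varepsilon(x)=K*\eta_\varepsilon(x)=K(x)\int_{B_{|x|}}\eta_\varepsilon,\qquad K^0=K.$$
An **$\varepsilon$-solution** is defined like a weak solution, with $K^\varepsilon$ in place of $K$. Exact solutions correspond to $\varepsilon=0$.

**Theorem 1 (stability without equi-integrability).** Let $\omega^n$ be $\varepsilon_n$-solutions on $[0,T]$, with $0\le\varepsilon_n\to0$ and $\|\omega^n_t\|\le M$. Let $v^n=K^{\varepsilon_n}*\omega^n$. Along a subsequence, $\omega^n_t\overset*\rightharpoonup\omega_t$ uniformly in $t$, and $v^n\to v=K*\omega$ in $C([0,T];L^p_{loc})$ for all $p<2$. Along this subsequence the following hold.

**(a)** Suppose there is $C_0$ such that, for every $t$ and every weak-$*$ cluster point $\lambda$ of $|\omega_t^n|$,
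$$\lambda(\{x\})\le C_0|\omega_t(\{x\})|\quad\text{for all }x.\tag{3}$$
Then $\omega$ is a weak solution. Condition (3) holds if, for each $t$, the negative parts $(\omega^n_t)^-$ are uniformly integrable functions.

**(b)** Suppose $\omega_t$ has no singular continuous part for a.e. $t$. Then $v$ has a unique flow $X$. If $X^n$ are flows of $v^n$, then $X^n_{s,t}\to X_{s,t}$ locally in measure, uniformly in $s,t$.

Part (b) makes no assumption on the signs, number or motion of the atoms.

**Theorem 2 (existence and stability).**

**(a)** Every $\omega_0\in\mathcal M$ with nonnegative singular part is the datum of a global weak solution.

**(b)** Let $f_0\in L^1$ and $z_i^0\in\mathbb R^2$ be arbitrary. Let $\gamma\in\ell^1(I)$ have nonzero entries and satisfy
$$\sum_{i\in J}|\gamma_i|\le C_0\Big|\sum_{i\in J}\gamma_i\Big|\quad\text{for all }J\subset I.\tag{4}$$
Then there is a global Lagrangian weak solution with data $(f_0,\gamma,z^0)$.

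**(c)** Under the hypotheses of (b), let $\omega^n$ be Lagrangian weak solutions on $[0,T]$. Assume $f^n_0\rightharpoonup f_0$ weakly in $L^1$, $\gamma^n\to\gamma$ in $\ell^1(I)$, and $z_i^n(0)\to z_i^0$. Then a subsequence converges to a Lagrangian weak solution with data $(f_0,\gamma,z^0)$. Velocities and flows converge as in Theorem 1, each $z_i^n$ converges uniformly, and $f^n_t\rightharpoonup f_t$ weakly in $L^1$ uniformly in $t$. If $f_0^n\to f_0$ strongly, then $f^n\to f$ in $C([0,T];L^1)$.

**(d)** Let $f_0\in L^1$, let $I$ be finite, and let the $z_i^0$ be distinct, without assuming (4). Then a Lagrangian weak solution exists on some $[0,T^*)$, $T^*>0$. Either $T^*=\infty$, or $\liminf_{t\uparrow T^*}\min_{i\neq j}|z_i-z_j|=0$.

Condition (4) holds if all $\gamma_i$ have one sign. It also holds if $I$ is finite and no nonempty subfamily has zero total circulation. Collisions are allowed in (b) and (c).

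**Corollary 3.** Let $\omega_0=f_0+\gamma\delta_{z^0}$, with $f_0\in L^1$ compactly supported and $\gamma\ne0$. A subsequence of the smooth Euler solutions with data $\omega_0*\eta_{1/n}$ converges to a Lagrangian weak solution with datum $\omega_0$. The velocities and flows converge as in Theorem 1.

In [3], a *Lagrangian solution* is an $L^1$ vorticity transported by the flow of its own velocity, and (1) is not required. Section 6 of [3] leaves open whether (1) follows.

**Theorem 4.** Every Lagrangian solution in the sense of [3] with $\omega_0\in L^1\cap L^{4/3}$ is a weak solution. For every $1\le p<4/3$ there are a nonzero, compactly supported $0\le\Omega\in L^p$ and a vector $U\ne0$ such that $\Omega(x-Ut)$ is a Lagrangian solution in the sense of [3] but not a weak solution.

The rescaled solutions $n^2\Omega(nx-n^2Ut)$ converge to a Dirac mass at $t=0$ and to zero for $t>0$. Hence (1) cannot be replaced by transport alone in Theorem 1.

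We do not construct flows for vorticities with a singular continuous part, such as vortex sheets. For those, only the Eulerian statements above apply.

Theorem 1 rests on two facts. First, at almost every time, the parabolic blow-up of $\omega$ at any atom is a stationary Dirac mass. Second, the renormalization defect of a bounded transported scalar is dominated by the singular part of $\omega$. For the second fact we average a commutator over scales, an idea used in [5, 13]. We then use radial test functions as in [12]. The passage from renormalization to flows follows DiPerna–Lions [11] and Ambrosio [1].

## 2. Compactness and the limit equation

We work in the setting of Theorem 1. Since $|K^\varepsilon|\le|K|$, splitting the kernel at $|x|=1$ gives, for $v$ and for each $v^n$,
$$v=v'+v'',\qquad\|v_t'\|_{L^1}+\|v_t''\|_{L^\infty}\le CM.\tag{5}$$
We also have
$$\mu_n\overset*\rightharpoonup\mu,\ \ \varepsilon_n\to0\quad\Longrightarrow\quad K^{\varepsilon_n}*\mu_n\to K*\mu\ \text{ in }L^p_{loc},\ p<2.\tag{6}$$
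Indeed, cut the kernel smoothly at radius $\delta$. The inner part has $L^p$ norm $O(\delta^{2/p-1})$. For large $n$ the outer part is a fixed function in $C_0$, so its convolutions converge pointwise and boundedly.

Write $H_\phi=k(x-y):\Phi_\phi(x,y)$, where
$$k(z)=\tfrac14\big(K(z)\otimes z+z\otimes K(z)\big),\qquad\Phi_\phi(x,y)=\int_0^1\nabla^2\phi(\theta x+(1-\theta)y)\,d\theta.$$
The matrix $k$ is symmetric and bounded, and $k(0)=0$. The function $\Phi_\phi$ is $O(|x-y|^{-1})$ and vanishes when the segment $[x,y]$ misses $\operatorname{supp}\phi$. Thus $\Phi_\phi\in C_0(\mathbb R^4)$. Define $k^\varepsilon$ in the same way from $K^\varepsilon$. The equation gives
$$\Big|\int\phi\,d(\omega^n_t-\omega^n_s)\Big|\le CM^2\|\nabla^2\phi\|_\infty|t-s|.\tag{7}$$
The Arzelà–Ascoli theorem and (6) prove the first assertion of Theorem 1.

Along a further subsequence, $P^n_t=k^{\varepsilon_n}(x-y)\,\omega^n_t\otimes\omega^n_t$ converges weak-$*$ in the dual of $L^1(0,T;C_0(\mathbb R^4))$. The limit is a bounded Borel family $P_t$ of symmetric-matrix-valued measures. Testing away from the diagonal shows that, for a.e. $t$,
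$$P_t=k(x-y)\,\omega_t\otimes\omega_t+D_t,$$
where $D_t$ is carried by the diagonal. We regard $D_t$ as a measure on $\mathbb R^2$; it is the defect measure of [20]. The curve $\omega$ is a weak solution if $D=0$.

Let $A_t$ be the image of $P_t\otimes d\theta$ under $(x,y,\theta)\mapsto\theta x+(1-\theta)y$. Passing to the limit in the equation gives
$$\int\phi\,d(\omega_t-\omega_0)=\int_0^t\!\!\int\Phi_\phi:dP_s\,ds=\int_0^t\!\!\int\nabla^2\phi:dA_s\,ds.\tag{8}$$
A nondegenerate segment passes through a given point for at most one $\theta$. Hence, for a.e. $t$,
$$A_t(\{x\})=D_t(\{x\})\quad\text{for every }x.\tag{9}$$

## 3. Blow-up at atoms

Given a point $(t_0,x_0)$ and a family of measures $\mu_t$, let $\mu^r_s$ be the image of $\mu_{t_0+r^2s}$ under $x\mapsto(x-x_0)/r$.

**Lemma 5.** Let $\omega,A$ be as in (8), and let $\sigma_t$ be any bounded Borel family in $\mathcal M$. For a.e. $t_0$ and every atom $x_0$ of $\omega_{t_0}$:

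1. $A_{t_0}(\{x_0\})=0$.
2. For $\mu\in\{\omega,\sigma\}$ and $\phi\in C_0$, we have $\int\phi\,d\mu_s^r\to\mu_{t_0}(\{x_0\})\phi(0)$ in $L^1((0,1),ds)$ as $r\to0$.

*Proof.* The set $\{(t,x):\omega_t(\{x\})\ne0\}$ is Borel and has countable sections. By the Lusin–Novikov theorem it is covered by the graphs of countably many Borel maps $a:[0,T]\to\mathbb R^2$. It suffices to treat one such map.

For $\mu\in\{\omega,A,\sigma\}$ and $j\in\mathbb N$ define the bounded measurable functions
$$m_\mu(t)=\mu_t(\{a(t)\}),\qquad g_{\mu,j}(t)=|\mu_t|\big(B_{1/j}(a(t))\setminus\{a(t)\}\big).$$
Almost every $t_0\in(0,T)$ is a Lebesgue point of all of them and a point of approximate continuity of $a$. Fix such a $t_0$, and put
$$x_0=a(t_0),\qquad z_r(s)=\frac{a(t_0+r^2s)-x_0}{r}.$$
We claim that, for $\phi\in C_c$,
$$\int_0^1\Big|\int\phi\,d\mu^r_s-m_\mu(t_0)\phi(z_r(s))\Big|\,ds\to0.\tag{10}$$
Fix $j$ and write $t=t_0+r^2s$. Outside a set of $s$ whose measure tends to zero, $|a(t)-x_0|<1/(2j)$. For those $s$ and small $r$, the support of $\phi((\cdot-x_0)/r)$ lies in $B_{1/j}(a(t))$. The integrand in (10) is then at most
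$$\|\phi\|_\infty\big(|m_\mu(t)-m_\mu(t_0)|+g_{\mu,j}(t)\big).$$
So the upper limit in (10) is at most $\|\phi\|_\infty g_{\mu,j}(t_0)$. Letting $j\to\infty$ proves the claim.

Now assume $m=m_\omega(t_0)\ne0$, and put $S=m_A(t_0)/m$. For $\phi\in C_c^\infty$ define
$$u_r^\phi(s)=\phi(0)+\int_0^sS:\nabla^2\phi(z_r(s'))\,ds'.$$
These functions are bounded and Lipschitz on $[0,1]$, uniformly in $r$. Equation (8) is invariant under the rescaling, and $\int\phi\,d\omega_0^r\to m\phi(0)$. Applying (10) to $\omega$ and $A$ therefore gives
$$u^\phi_r-\phi(z_r)\to0\quad\text{in }L^1(0,1).\tag{11}$$
It follows that $w_r=u_r^{\phi^2}-(u_r^\phi)^2$ tends to zero in $L^1$. By the Lipschitz bound it tends to zero uniformly. Moreover,
$$w_r'=2S\nabla\phi(z_r)\cdot\nabla\phi(z_r)+2\big(\phi(z_r)-u_r^\phi\big)\,S:\nabla^2\phi(z_r).$$
Using (11) again, we obtain
$$\int_0^sS\nabla\phi(z_r)\cdot\nabla\phi(z_r)\,ds'\to0\qquad(0\le s\le1).\tag{12}$$

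Take $\chi\in C_c^\infty(B_1)$ with $\chi(0)=1$. There is $s_0>0$, independent of $r$, such that $u_r^\chi\ge1/2$ on $[0,s_0]$. By (11), the measure of $\{s\le s_0:z_r(s)\notin B_1\}$ tends to zero.

In (12), take $s=s_0$ and $\phi(x)=\xi\cdot x$ on $B_1$. This gives $S\xi\cdot\xi=0$ for every $\xi$. Since $S$ is symmetric, $S=0$, which is assertion 1. Now (11) says that $\phi(z_r)\to\phi(0)$ in $L^1$. Assertion 2 follows from (10) and density. ∎

**Proof of Theorem 1(a).** Write $\omega_t^{at}$ for the atomic part of $\omega_t$. Let $\zeta\in C_c((0,T)\times\mathbb R^2)$ be matrix-valued, and let $\chi_\delta(z)=(1-|z|/\delta)_+$. Test $P^n$ with $\zeta(t,x)\chi_\delta(x-y)$, and let $n\to\infty$ and then $\delta\to0$. Fatou's lemma for bounded sequences gives
$$\Big|\iint\zeta:dD_t\,dt\Big|\le C\int_0^TQ(t)\,dt,$$
where
$$Q(t)=\lim_{\delta\to0}\limsup_n\iint|\zeta(t,x)|\chi_\delta(x-y)\,d|\omega^n_t|\,d|\omega^n_t|.$$

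Fix $t$. Choose $\delta_j\to0$ and $n_j\to\infty$ along which the last integral tends to $Q(t)$ and $|\omega_t^{n_j}|\overset*\rightharpoonup\lambda$. By monotonicity in $\delta$, we have $Q(t)\le\iint|\zeta|\chi_\delta\,d\lambda\,d\lambda$ for every $\delta$. Hence, by (3),
$$Q(t)\le\sum_x|\zeta(t,x)|\lambda(\{x\})^2\le C_0M\int|\zeta(t,\cdot)|\,d|\omega^{at}_t|.$$
So for a.e. $t$ the measure $D_t$ is carried by the atoms of $\omega_t$. By (9) and Lemma 5 it vanishes on each of them. Thus $D=0$.

Finally, $|\omega^n_t|=\omega_t^n+2(\omega_t^n)^-$. If the negative parts are uniformly integrable, then $\lambda-\omega_t$ is absolutely continuous, and (3) holds with $C_0=1$. ∎

## 4. Renormalization and flows

In this section $\omega$ satisfies (8) and has no singular continuous part for a.e. $t$. A *bounded solution* is a weak-$*$ continuous map $\rho:[0,T]\to L^\infty$ with $\partial_t\rho+\operatorname{div}(v\rho)=0$.

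**Proposition 6.** If $\rho$ is a bounded solution, so is $\rho^2$.

*Proof.* Assume $|\rho|\le1$ and fix $t_1\in(0,T]$. Outside $[0,t_1]$, set $\omega$ and $v$ to zero and extend $\rho$ constantly in time. The continuity equation then holds on $\mathbb R\times\mathbb R^2$. It suffices to show that
$$\sigma:=\partial_t\rho^2+\operatorname{div}(v\rho^2)=0\quad\text{on }\mathbb R\times\mathbb R^2.$$
Indeed, this gives $\int\phi(\rho_{t_1}^2-\rho_0^2)=\int_0^{t_1}\!\int\rho^2v\cdot\nabla\phi$ for every $t_1$.

*Step 1: $\sigma$ is dominated by the singular part of $\omega$.* Let a superscript $\ell$ denote spatial convolution with $\eta_\ell$, and put $\tau^\ell=(v\rho)^\ell-v^\ell\rho^\ell$. Then $\tau^\ell\to0$ in $L^1_{loc}$, and
$$\partial_t(\rho^\ell)^2+\operatorname{div}\big(v^\ell(\rho^\ell)^2+2\rho^\ell\tau^\ell\big)=2\tau^\ell\cdot\nabla\rho^\ell.$$
So $2\tau^\ell\cdot\nabla\rho^\ell\to\sigma$ in distributions.

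At a fixed time, $\tau^\ell=\int\tau_y^\ell\,d\omega_t(y)$, where
$$\tau^\ell_y(x)=\int\eta_\ell(x-x')K(x'-y)\big(\rho(x')-\rho^\ell(x)\big)\,dx'.$$
Set
$$G_\ell=|\rho*(x\eta)_\ell|+|\rho*(\nabla\eta)_\ell|,\qquad d=\ell+|x-y|.$$
We claim that
$$|\tau_y^\ell(x)|\le C\big(\ell G_\ell(x)d^{-2}+\ell^2d^{-3}\big).$$
For $|x-y|\le2\ell$ this follows from $|\tau^\ell_y|\le C/\ell$. Otherwise, expand $K(x'-y)$ at $x'=x$. The constant term integrates to zero. The linear term is bounded by $C\ell G_\ell d^{-2}$, because $\int x\eta=0$. The remainder is $O(\ell^2d^{-3})$.

Since $|\nabla\rho^\ell|\le G_\ell/\ell$, Young's inequality gives, for every $0<\kappa\le1$,
$$|\tau_y^\ell\cdot\nabla\rho^\ell|\le C\big(\kappa^{-1}G_\ell^2d^{-2}+\kappa\ell^2d^{-4}\big).\tag{13}$$

The kernels in $G_\ell$ are smooth, have mean zero, and are supported in $B_\ell$. Plancherel's theorem, applied to $(\rho_t-c)1_{B_{2r}(y)}$, gives
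$$\int_0^r\!\!\int_{B_r(y)}G_\ell^2\,dx\,\frac{d\ell}\ell\le Cr^2\operatorname{osc}(t,y,r),\tag{14}$$
where
$$\operatorname{osc}(t,y,r)=\min_c\frac1{|B_{2r}|}\int_{B_{2r}(y)}|\rho_t-c|^2\le1.$$

For $\varphi\in C_c^\infty(\mathbb R\times\mathbb R^2)$ and $0<\delta<1/2$ define
$$J_\delta(t,y)=\frac1{|\log\delta|}\int_\delta^1\!\!\int|\varphi|\,|\tau^\ell_y\cdot\nabla\rho^\ell|\,dx\,\frac{d\ell}\ell.$$
Logarithmic averaging preserves limits, so
$$|\langle\sigma,\varphi\rangle|\le2\limsup_{\delta\to0}\int_0^{t_1}\!\!\int J_\delta\,d|\omega_t|\,dt.$$

Write $d^{-2}=2\int_d^\infty r^{-3}dr$, and note that $r>d$ implies $r>\ell$ and $x\in B_r(y)$. Use (14) for $r<1$. For $r\ge1$, use (14) on finitely many unit balls covering the spatial support of $\varphi$. This gives
$$\int_\delta^1\!\!\int|\varphi|\frac{G_\ell^2}{d^2}\,dx\,\frac{d\ell}\ell\le C_\varphi+C\int_\delta^1\Big(\sup_{B_r(y)}|\varphi(t,\cdot)|\Big)\operatorname{osc}(t,y,r)\,\frac{dr}r.$$
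The other kernel in (13), $\ell^2d^{-4}$, is a constant multiple of an approximate identity. Therefore $J_\delta$ is bounded uniformly in $\delta,t,y$, and
$$\limsup_{\delta\to0}J_\delta(t,y)\le C|\varphi(t,y)|\Big(\kappa+\kappa^{-1}\limsup_{r\to0}\operatorname{osc}(t,y,r)\Big).$$
Taking $\kappa=1$ bounds the left side by $C|\varphi(t,y)|$ everywhere. Letting $\kappa\to0$ shows that it vanishes at the Lebesgue points of $\rho_t$. The absolutely continuous part of $\omega_t$ thus contributes nothing, and Fatou's lemma yields
$$|\langle\sigma,\varphi\rangle|\le C\int_0^{t_1}\!\!\int|\varphi|\,d|\omega_t^{at}|\,dt.$$
Hence $\sigma=\sigma_t\,dt$ for a Borel family with $|\sigma_t|\le C|\omega^{at}_t|$.

*Step 2: $\sigma_t$ vanishes at the atoms.* Let $t_0\in(0,t_1)$ and $x_0$ be as in Lemma 5. Put $m=\omega_{t_0}(\{x_0\})$ and $c=\sigma_{t_0}(\{x_0\})$. The functions $\vartheta^r(s,x)=\rho^2(t_0+r^2s,x_0+rx)$ satisfy
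$$\partial_s\vartheta^r+\operatorname{div}\big((K*\omega^r_s)\vartheta^r\big)=\sigma^r_s.$$
By Lemma 5, along a sequence $r\to0$ we have $\omega^r_s\overset*\rightharpoonup m\delta_0$ for a.e. $s\in(0,1)$. By (5) and (6), $K*\omega^r\to mK$ in $L^1_{loc}$. Any weak-$*$ limit $0\le\vartheta\le1$ of $\vartheta^r$ therefore solves
$$\partial_s\vartheta+\operatorname{div}(mK\vartheta)=c\,\delta_0\quad\text{on }(0,1)\times\mathbb R^2.$$
Test with $h(s)\chi(x/R)$, where $\int h=1$, $\chi$ is radial and $\chi(0)=1$. Since $K\cdot\nabla\chi=0$, we get $|c|\le CR^2$. Letting $R\to0$ gives $c=0$. Thus $\sigma=0$. ∎

**Proof of Theorem 1(b).**

*Uniqueness of bounded solutions.* Let $\rho_0=0$. Test the equation for $\rho^2$ with $\beta(|x|+Lt-R)$. Here $L\ge\|v''\|_\infty$, $R>LT$, and $\beta$ is smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. We obtain
$$\int_{B_{R-LT}}\rho_t^2\le C\int_0^T\!\!\int_{|x|\ge R-LT}|v'|.$$
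The right side tends to zero as $R\to\infty$, so $\rho=0$.

*The flow.* Solutions with data in $L^1\cap L^\infty$ exist and obey the maximum principle, by mollification of $v$. We use Ambrosio's theorem [1, §3], also stated in [8, Theorem 2.1]:

> If $v$ satisfies (5) and the continuity equation has existence and uniqueness in $L^\infty(0,T;L^1\cap L^\infty)$, then there is a unique $X$, solving the ODE for a.e. $x$, such that for each $R$ the measures $(X_t)_\#(1_{B_R}dx)$ have uniformly bounded densities.

These densities are bounded solutions, so they are at most $1$. Letting $R\to\infty$ shows that $(X_t)_\#dx$ is a bounded solution with datum $1$. By uniqueness it equals $dx$.

Thus $V_tg=g\circ X_t$ is an isometry of $L^2$. For $g\in L^1\cap L^\infty$, the function $V_t^*g=(X_t)_\#g$ is the bounded solution with datum $g$. Proposition 6 and uniqueness give $(V_t^*g)^2=V_t^*(g^2)$. Integrating, we get $\|V_t^*g\|_2=\|g\|_2$. So $V_t$ is unitary, which means that $X_t$ is invertible up to null sets.

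*Stability.* Define the unitary operators $V^n_t$ from $X^n$. For $g\in L^1\cap L^\infty$, the curves $(V^n_t)^*g$ solve the continuity equation for $v^n$. By (5) they are weak-$*$ equicontinuous. Since $v^n\to v$ in $L^1_{loc}$, their only cluster point is $V_t^*g$.

Hence $V^n_{t_n}\to V_t$ in the weak operator topology whenever $t_n\to t$. Unitary operators converging weakly to a unitary operator converge strongly, and so do their adjoints. Consequently, for $(s_n,t_n)\to(s,t)$ and $g\in L^2$,
$$g\circ X^n_{s_n,t_n}=(V^n_{t_n})^*V^n_{s_n}g\ \to\ g\circ X_{s,t}\quad\text{in }L^2.\tag{15}$$
If $g$ is only locally bounded, apply (15) to $1_{B_R}$ and $g1_{B_R}$ and let $R\to\infty$. This shows that the convergence (15) holds locally in measure. Take $g(x)=x$. The same argument for the constant sequence $X^n=X$ shows that $X_{s,t}$ is continuous in $(s,t)$ for local convergence in measure. The convergence is therefore uniform in $s,t$. ∎

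## 5. Proofs of Theorem 2 and Corollary 3

For $\varepsilon>0$ the kernel $K^\varepsilon$ is smooth, bounded, Lipschitz, odd and divergence free. Given $\omega_0\in\mathcal M$, Picard iteration in $\mathrm{id}+C_b$ solves
$$\partial_tX_t^\varepsilon(x)=\int K^\varepsilon\big(X^\varepsilon_t(x)-X^\varepsilon_t(y)\big)\,d\omega_0(y),\qquad X_0^\varepsilon=\mathrm{id},\tag{16}$$
for all time. The maps $X^\varepsilon_t$ are measure-preserving diffeomorphisms. By oddness, $(X_t^\varepsilon)_\#\omega_0$ is an $\varepsilon$-solution.

**Proof of (a).** The negative parts of these $\varepsilon$-solutions are rearrangements of $\omega_0^-\in L^1$. Apply Theorem 1(a) and a diagonal argument in $T$. ∎

**Proof of (b) and (c).** We prove (c) more generally for $\varepsilon_n$-solutions of the form (2), with $X^n$ a flow of $K^{\varepsilon_n}*\omega^n$. Then (b) follows from (16) and a diagonal argument. Let $M$ bound $\|f_0^n\|_1+\|\gamma^n\|_{\ell^1}$, and put $\mu^n=\omega^n-f^n$.

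*Step 1: equicontinuity of $\mu^n$.* By the Dunford–Pettis theorem,
$$e(\Lambda):=\sup_n\int_{\{|f^n_0|>\Lambda\}}|f_0^n|\to0\quad\text{as }\Lambda\to\infty.$$
We have $\int\phi(f^n_t-f^n_s)=\int(\phi\circ X^n_t-\phi\circ X^n_s)f_0^n$. Split $f_0^n$ at height $\Lambda$. The ODE, measure preservation and (5) give
$$\Big|\int\phi(f^n_t-f^n_s)\Big|\le2\|\phi\|_\infty e(\Lambda)+CM(\Lambda+M)\|\nabla\phi\|_\infty|t-s|.\tag{17}$$
Together with (7), this yields
$$\Big|\int\phi\,d(\mu^n_t-\mu^n_s)\Big|\le2\|\phi\|_\infty e(\Lambda)+C_M\big((1+\Lambda)\|\nabla\phi\|_\infty+\|\nabla^2\phi\|_\infty\big)|t-s|.\tag{18}$$
So, along a subsequence, $\mu_t^n\overset*\rightharpoonup\mu_t$ uniformly in $t$, and $\mu$ satisfies (18). Take $\phi=\chi(\cdot/R)$ with $\chi(0)=1$. Letting $R\to\infty$ and then $\Lambda\to\infty$ gives
$$\mu_t(\mathbb R^2)=\mu_0(\mathbb R^2)=\sum_j\gamma_j.\tag{19}$$

*Step 2: compactness of each path.* Suppose $t_n\to t$ along a subsequence. After a further extraction, $z_j^n(t_n)\to y_j\in\mathbb R^2\cup\{\infty\}$ for every $j$. Since $\gamma^n\to\gamma$ in $\ell^1$,
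$$\mu_t=\sum_{y_j\ne\infty}\gamma_j\delta_{y_j}.$$
By (19), $\sum_{y_j=\infty}\gamma_j=0$. By (4), no $y_j$ is infinite. By (4) again, every $y_j$ is an atom of $\mu_t$.

Thus, for each $i$, the paths $z_i^n$ are uniformly bounded. Moreover, whenever $t_n\to t$, every cluster point of $z_i^n(t_n)$ is an atom of $\mu_t$.

Suppose $(z_i^n)_n$ is not equicontinuous. Along a subsequence there are $s_n,t_n\to t$ with $z_i^n(s_n)\to y$ and $z_i^n(t_n)\to y'\ne y$. For each $0<r<|y-y'|$, continuity provides times $\tau_n\to t$ with $|z_i^n(\tau_n)-y|=r$. Then $\mu_t$ has an atom on each of uncountably many disjoint circles, which is impossible.

After a diagonal extraction, $z_i^n\to z_i$ uniformly for every $i$, and $\mu_t=\sum_i\gamma_i\delta_{z_i(t)}$.

*Step 3: the limit equation.* The functions $f_t^n$ are rearrangements of $f_0^n$. So all weak-$*$ cluster points of $f^n_t$ and $|f^n_t|$ are absolutely continuous. It follows that the limit $\omega_t$ has no singular continuous part. Also, every cluster point $\lambda$ of $|\omega^n_t|$ satisfies
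$$\lambda(\{x\})\le\sum_{z_i(t)=x}|\gamma_i|\le C_0|\omega_t(\{x\})|.$$
Both parts of Theorem 1 apply. Thus $\omega$ is a weak solution, and the flows converge to its flow $X$.

*Step 4: the transported part.* Put $f_t=f_0\circ X_t^{-1}$, and let $t_n\to t$ and $g\in L^\infty$. By Section 4, $g\circ X^n_{t_n}\to g\circ X_t$ boundedly and locally in measure. The $f_0^n$ converge weakly, and are uniformly integrable and tight. Hence
$$\int gf^n_{t_n}=\int(g\circ X^n_{t_n})f^n_0\to\int(g\circ X_t)f_0=\int gf_t.$$
This proves (2) and the weak convergence.

For $h\in L^1\cap L^2$, (15) gives $h\circ(X^n_{t_n})^{-1}\to h\circ X_t^{-1}$ in $L^2$. The $L^1$ norms are all equal, so the convergence also holds in $L^1$. These compositions are $L^1$ isometries, so the strong convergence statement follows by density. ∎

**Proof of (d).** Let $|z_i^0-z_j^0|\ge4d>0$ for $i\neq j$, and use the approximations (16). Choose a vector-valued $\phi_*\in C_c^\infty(B_{2d})$ with $\phi_*(x)=x$ on $\overline B_d$. As long as every $z_j^n$ stays in $\overline B_d(z_j^0)$, estimate (18) with $\phi=\phi_*(\cdot-z_i^0)$ gives
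$$|\gamma_i|\,|z^n_i(t)-z_i^n(s)|\le C_{d,M}\inf_{\Lambda>0}\big(e(\Lambda)+(1+\Lambda)|t-s|\big).$$
So the paths stay in these balls, and are equicontinuous, up to a time $T_0>0$. This time depends only on $d$, $\gamma$ and the distribution function of $f_0$. Steps 3 and 4 apply on $[0,T_0]$ with $C_0=1$.

The distribution function is conserved. We can therefore restart and concatenate, with time steps bounded below as long as the mutual distances are bounded below. ∎

**Proof of Corollary 3.** By reflection, assume $\gamma>0$. Write $\omega^n=f^n+\mu^n$, where $f^n$ and $\mu^n\ge0$ are the transported mollifications of $f_0$ and $\gamma\delta_{z^0}$.

Step 1 applies unchanged. It gives $\mu_t^n\overset*\rightharpoonup\mu_t\ge0$ with $\mu_t(\mathbb R^2)=\gamma$. No mass is lost, so $(\mu_t^n)_n$ is tight. Estimate (17) also holds for $|f^n|$, and shows that $(|f^n_t|)_n$ is tight.

The energy $E_n=-\iint\log|x-y|\,\omega^n_t(x)\omega_t^n(y)\,dx\,dy$ of the smooth solution is conserved. We have $|f^n|+\mu^n\le Cn^2$ and hence $|v^n|\le Cn$. So for $t\le T$ all supports lie in $B_{Cn}$. On that ball, for $0<r<1<R$ and $n\geq2$,
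$$\big|\log|x-y|\big|\le\log_+\frac1{n|x-y|}+\big(1_{|x-y|\le r}+C1_{|x-y|\ge R}\big)\log n+C_{r,R}.$$
By the $L^\infty$ bound, the first term contributes $O(1)$ to the energy. Divide by $\log n$ and let $n\to\infty$, then $r\to0$ and $R\to\infty$. Tightness and uniform integrability show that the terms containing $f^n$ are $o(\log n)$, and that
$$\limsup_n\frac{E_n}{\log n}\le\sum_x\mu_t(\{x\})^2.$$

At $t=0$ the self-energy of $\mu^n_0$ is $\gamma^2\log n+O(1)$, so $E_n/\log n\to\gamma^2$. Therefore $\sum_x\mu_t(\{x\})^2\ge\mu_t(\mathbb R^2)^2$, which forces $\mu_t=\gamma\delta_{z(t)}$. The path $z$ is continuous because $\mu$ is. Steps 3 and 4 complete the proof. ∎

## 6. Proof of Theorem 4

If $\omega_0\in L^1\cap L^{4/3}$, measure preservation and the Hardy–Littlewood–Sobolev inequality give
$$\iint\frac{|\omega_t(x)||\omega_t(y)|}{|x-y|}\,dx\,dy\le C\|\omega_0\|_{4/3}^2.$$
We may therefore integrate $\frac d{dt}\phi(X_t)$ against $\omega_0$ and symmetrize by Fubini's theorem. This proves (1).

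Now let $p<4/3$. Choose $\alpha\in(1/3,1/2)$ with $p<2/(2-\alpha)$, and $\kappa$ with
$$1-\alpha<\kappa<2-3\alpha<1.$$
We perturb a radial vortex whose stream function is $|x|^\alpha$ near the origin. The construction is motivated by the homogeneous stream functions $\sqrt{|x|+cx_1}$ of Luo and Shvydkoy [23].

*The radial vortex.* Use coordinates $x=e^s(\cos\theta,\sin\theta)$, with $(s,\theta)\in\mathbb R\times\mathbb T$. Choose a smooth nondecreasing $m>0$ with $m(s)=\alpha e^{\alpha s}$ for $s\le0$, and $m$ constant for $s\ge1$. Put $\Psi(s)=\int_{-\infty}^sm$, and define $0\le F\in C^\infty(0,\infty)$ by
$$F(\Psi(s))=e^{-2s}m'(s).$$
Then $\Delta_x\Psi=F(\Psi)$ off the origin. We have $F(\psi)=\alpha^2\psi^{1-2/\alpha}$ for $\psi\le1$, and $F(\psi)=0$ for $\psi\ge\Psi(1)$.

The linearized operator is
$$L=\partial_s^2+\partial_\theta^2-W,\qquad W=e^{2s}F'(\Psi)=\frac{m''-2m'}m.$$
Here $W=\alpha^2-2\alpha$ for $s\le0$, and $W=0$ for $s\ge1$.

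The positive function $q=e^{-s}m$ solves $q''=(1+W)q$. So does $q_1=q\int_{-\infty}^sq^{-2}$, and hence $L(q_1\cos\theta)=0$. For $s\le0$, $q_1$ is a constant multiple of $e^{(1-\alpha)s}$. For $s\ge1$,
$$q_1=\frac{e^s}{2m(1)}+O(e^{-s}).$$

*A right inverse.* For $g$ supported in $\{s\le2\}$, put $\|g\|_Y=\|e^{-\kappa s}g\|_{L^2(ds\,d\theta)}$. For continuous $w$, put $\|w\|_Z=\sup_{s\le2}e^{-\kappa s}|w|$. We construct linear maps $g\mapsto\mathcal Rg$ and $g\mapsto b(g)\in\mathbb R^2$ such that
$$L\mathcal Rg=g,\qquad\|\mathcal Rg\|_Z+|b(g)|\le C\|g\|_Y,\qquad\mathcal Rg=b(g)\cdot x+o(|x|)\ \text{ as }|x|\to\infty.\tag{20}$$

For the angular Fourier modes $j=0,\pm1$, let $\beta_j^2=j^2+\alpha^2-2\alpha$. For $s\le0$ set
$$w_j(s)=\int_{-\infty}^s\frac{\sinh\beta_j(s-s')}{\beta_j}\,g_j(s')\,ds'.$$
Since $|\operatorname{Re}\beta_j|\le1-\alpha<\kappa$, the Cauchy–Schwarz inequality gives $|w_j|+|w_j'|\le Ce^{\kappa s}\|g\|_Y$. Continue $w_j$ to $s>0$ by the ODE $w_j''=(j^2+W)w_j+g_j$. For $s>2$, the function $w_0$ is affine, and $w_{\pm1}$ are combinations of $e^s$ and $e^{-s}$. The coefficients of $e^s$ define $b(g)$.

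On the subspace of modes $|j|\ge2$, write $w=e^{\kappa s}u$. The bilinear form of $-e^{-\kappa s}Le^{\kappa s}$ is bounded on $H^1$, and its value at $(u,u)$ is
$$\int u_s^2+u_\theta^2+(W-\kappa^2)u^2.$$
This is at least $(3-\kappa^2)\int u^2$, because $\int u_\theta^2\ge4\int u^2$ and
$$\int u_s^2+(1+W)u^2=\int(u_s-uq'/q)^2\ge0.$$
Since $W$ is bounded, the form is coercive in $H^1$. The Lax–Milgram theorem and the equation give a solution with $\|u\|_\infty\le C\|u\|_{H^2}\le C\|g\|_Y$. This part of $\mathcal Rg$ is $O(|x|^\kappa)=o(|x|)$. Adding the modes proves (20).

*The nonlinear problem.* Define
$$N(\phi)=1_{s\le2}\,e^{2s}\big[F(\Psi+\phi)-F(\Psi)-F'(\Psi)\phi\big].$$
Let $\phi=\varepsilon q_1\cos\theta+w$ with $\|w\|_Z\le\varepsilon$. Since $1-\alpha>\alpha$, for small $\varepsilon$ we have
$$|\phi|\le C\varepsilon e^{(1-\alpha)s}\le\Psi/2\quad\text{on }\{s\le2\}.$$
On that set, $e^{2s}|F''(\psi)|\le Ce^{-\alpha s}$ for $\psi\ge\Psi/2$. For two such functions $\phi,\tilde\phi$ this gives
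$$|N(\phi)|\le C\varepsilon^2e^{(2-3\alpha)s},\qquad|N(\phi)-N(\tilde\phi)|\le C\varepsilon e^{(1-2\alpha+\kappa)s}\|w-\tilde w\|_Z.$$
Both exponents exceed $\kappa$. The corresponding $Y$ norms are therefore at most $C\varepsilon^2$ and $C\varepsilon\|w-\tilde w\|_Z$.

For small $\varepsilon$, the map $w\mapsto\mathcal RN(\varepsilon q_1\cos\theta+w)$ is thus a contraction of the ball $\|w\|_Z\le\varepsilon$ of functions on $\{s\le2\}$. Extend its fixed point to the whole cylinder by the same formula, and put $\psi=\Psi+\varepsilon q_1\cos\theta+w$. Then
$$\Delta_x\psi=\Omega:=1_{s\le2}F(\psi)\quad\text{on }\mathbb R^2\setminus\{0\}.$$
At infinity $\psi=b\cdot x+o(|x|)$, where
$$b=\frac{\varepsilon}{2m(1)}(1,0)+O(\varepsilon^2)\ne0.$$

For small $\varepsilon$ we have $\psi>\Psi(1)$ on $\{3/2\le s\le2\}$, so $\Omega$ vanishes there. Elliptic regularity shows that $\psi$ and $\Omega$ are smooth off the origin. Near the origin, $\psi\asymp|x|^\alpha$ and $\Omega\asymp|x|^{\alpha-2}$. Thus $\Omega\ge0$ is nonzero, compactly supported and in $L^p$.

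*The travelling wave.* The function $\psi-\frac1{2\pi}\log|\cdot|*\Omega$ is harmonic off the origin and bounded near it. It equals $b\cdot x+o(|x|)$ at infinity. By the removable singularity theorem and Liouville's theorem, it is $b\cdot x$ plus a constant. Hence
$$\nabla^\perp\psi=K*\Omega-U,\qquad U=-b^\perp\ne0.$$

Trajectories of $\nabla^\perp\psi$ conserve $\psi$. They cannot reach the origin, since $\psi\asymp|x|^\alpha$ there. The field is also bounded at infinity. It therefore generates a global measure-preserving flow $Y_t$ on $\mathbb R^2\setminus\{0\}$, and $\Omega\circ Y_t=\Omega$.

Put $X_t=Y_t+Ut$ and $\omega_t=\Omega(\cdot-Ut)$. Then $X$ is the flow of $K*\omega$, and $\omega_t\circ X_t=\Omega$. So $\omega$ is a Lagrangian solution in the sense of [3].

Finally, take $\phi(x)=U\cdot x$ on a ball containing the supports of all $\omega_t$, $t\le T$. The right side of (1) is zero, while the left side is $t|U|^2\int\Omega>0$ for $t>0$. So $\omega$ is not a weak solution. ∎
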